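\documentclass[a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem*{remarks*}{Remarks}
\newtheorem*{remark*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\wf}{\widehat{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Fourier rearrangement and symmetry for non-even exponents]{The range of the Fourier rearrangement principle and radial symmetry for non-even exponents}
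\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lenzmann and Sok showed that symmetric-decreasing rearrangement in Fourier space does not decrease the $L^p$-norm if $p$ is an even integer, and they deduced radial symmetry of ground states for operators of arbitrary order. We prove that this inequality fails for every other finite $p>2$, in every dimension. We also remove the continuity hypothesis from their description of the equality cases.

Our main result is that radial symmetry nevertheless holds for \emph{all} subcritical $p$, for a large class of operators of order at most $d-1$ on $\R^d$. This includes: i) Gagliardo--Nirenberg optimizers in $H^s(\R^d)$ whenever $d\geq 2s+1$, and ii) ground states of the biharmonic NLS in all dimensions $d\geq5$. The key tool is a strict inequality for angular derivatives. For the remaining pairs $(d,s)$ we prove symmetry of Gagliardo--Nirenberg optimizers when $p$ is close to the critical exponent, which means all large $p$ if $2s\geq d$.
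\end{abstract}

\maketitle

\section{Introduction and Main Results}

Does a rotation invariant variational problem have radial minimizers? We study this question for ground states of
\be\label{eq:NLS}
LQ+\lambda Q-|Q|^{p-2}Q=0\quad\mbox{in }\R^d,
\ee
where $\lambda>0$ and $L$ is a Fourier multiplier with radial symbol $\omega$. The model case is $L=\Delta^2$. For operators of order greater than two, ground states may change sign, and Schwarz symmetrization, moving planes and the reflection method of \cite{Lo,Ma} are in general unavailable.

Lenzmann and Sok \cite{LeSo} approached the problem through the \textbf{Fourier rearrangement}
$$
f^\sharp=\FF^{-1}\{(\FF f)^*\},\qquad (\FF f)(\xi)=\wf(\xi)=\int_{\R^d}e^{-2\pi ix\cdot\xi}f(x)\,dx,
$$
where $*$ denotes the symmetric-decreasing rearrangement. They work with the following operators.

\begin{assumption}\label{ass:1}
The symbol $\omega$ is radial, strictly increasing in $|\xi|$, and $0\leq\omega(\xi)\leq C(1+|\xi|^{2s})$ for some $s\geq0$.
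\end{assumption}

Their main theorem states that, for $p\in\{4,6,8,\dots\}\cup\{\infty\}$ and $f\in H^s\cap\FF(L^{p'})$,
\be\label{ineq:LS}
\langle f^\sharp,Lf^\sharp\rangle\leq\langle f,Lf\rangle\quad\mbox{and}\quad\|f\|_{L^p}\leq\|f^\sharp\|_{L^p}.
\ee
If $\wf$ is continuous, they show that equality in both forces $f=e^{i\alpha}f^\sharp(\cdot-x_0)$. Radial symmetry of ground states for even $p$ follows. They ask whether continuity can be dropped, and whether the second inequality can fail for non-even $p$. Our first result answers both questions.

\begin{theorem}[The Rearrangement Principle in Optimal Form]\label{thm:rearr}
Let $d\in\N$ and $2<p\leq\infty$.
\begin{itemize}
\item[(i)] Suppose that $p$ is an even integer or $p=\infty$, that $L$ satisfies Assumption \ref{ass:1}, and that $f\in H^s(\R^d)\cap\FF(L^{p'}(\R^d))$. Then equality holds in both inequalities in \eqref{ineq:LS} if and only if $f=e^{i\alpha}f^\sharp(\cdot-x_0)$ for some $\alpha\in\R$ and $x_0\in\R^d$.
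\item[(ii)] For every other $p$ there is a real-valued Schwartz function $f$ with
$$
|\wf|=(\wf)^*\quad\mbox{and}\quad\|f\|_{L^p}>\|f^\sharp\|_{L^p}.
$$
\end{itemize}
\end{theorem}

By (ii), Fourier rearrangement cannot give symmetry for any further exponent. This is a serious restriction: for $L=\Delta^2$ and $d\geq8$, no even integer $p>2$ is subcritical. Symmetry itself is still expected. Lenzmann and Weth \cite{LeWe} proved that it can break for $L=\Delta^2-\beta\Delta$ with $\beta<0$, and they expect no symmetry breaking when $\beta\geq0$. For non-even $p$, the only results we know of concern the range $\beta\geq2\sqrt\lambda$, where the equation is a cooperative second-order system \cite{BoNa,BCDN}, and small perturbations of second-order equations \cite{CHS}. The Fourier methods developed further in \cite{BLSS} again require $p$ to be even.

Our main result removes the parity condition for the following operators.

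\begin{assumption}\label{ass:2}
We have $d\geq4$ and $L=F\big((-\Delta)^{(d-1)/2}\big)$, where $F$ is a complete Bernstein function. That is,
\be\label{eq:CBF}
F(t)=a+bt+\int_{(0,\infty)}\frac{t}{t+\mu}\,d\rho(\mu)
\ee
with $a,b\geq0$ and a positive measure $\rho$ such that $\int(1+\mu)^{-1}d\rho<\infty$. Moreover, $1+\omega(\xi)$ is comparable to $(1+|\xi|^2)^s$ for some $s>0$.
\end{assumption}

\begin{remark*}
A function $F\geq0$ on $(0,\infty)$ has the form \eqref{eq:CBF} if it extends holomorphically to $\mathbb C\setminus(-\infty,0]$ and maps the upper half-plane into itself \cite[Theorem 6.2]{SSV}. Hence the following operators are admissible, as are their positive linear combinations.
\begin{itemize}
\item $(-\Delta)^s$ and $(1-\Delta)^s$ for $0<s\leq(d-1)/2$.
\item $\Delta^2-\beta\Delta$ for $\beta\geq0$ and $d\geq5$.
\end{itemize}
\end{remark*}

Put $p_*=2d/(d-2s)$ if $2s<d$, and $p_*=\infty$ otherwise. For $2<p<p_*$ we set
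\be\label{def:S}
\qq(u)=\langle u,Lu\rangle+\lambda\|u\|_{L^2}^2,\qquad S_p=\inf_{0\neq u\in H^s(\R^d)}\frac{\qq(u)}{\|u\|_{L^p}^2}.
\ee
A \textbf{ground state} is a complex-valued minimizer, normalized so that it solves \eqref{eq:NLS}. A real solution $Q\neq0$ has \textbf{Morse index one} if the form
$$
\hh(\psi)=\qq(\psi)-(p-1)\int_{\R^d}|Q|^{p-2}\psi^2\,dx
$$
is not negative definite on any two-dimensional space of real functions in $H^s(\R^d)$.

\begin{theorem}[Radial Symmetry for All Exponents]\label{thm:main}
Let $L$ satisfy Assumption \ref{ass:2}, let $\lambda>0$, and let $2<p<p_*$ be arbitrary. Then every real solution $Q\in H^s(\R^d)$ of \eqref{eq:NLS} with Morse index one is radial about some point. In particular, every ground state is radial and real-valued, up to a translation and a constant phase.
\end{theorem}

\begin{remarks*}
1) The theorem covers real local minimizers, including those of the energy at fixed mass when the Lagrange multiplier $\lambda$ is positive. In this respect it goes beyond \cite{LeSo} for even $p$ as well.

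2) The proof rearranges the angular derivatives of $Q$ instead of $Q$. The field $x\wedge\nabla Q$ lies in the kernel of $\hh$. Contracting it with $x/|x|$ preserves its length at every point, and we show that this strictly lowers its kinetic energy. If the origin is placed at the geometric median of $|Q|^p$, this contradicts the Morse index.

3) Summing a second variation over the conformal vector fields of a sphere is an idea of Lawson--Simons \cite{LaSi} and Xin \cite{Xi}. Choosing a center to obtain orthogonality goes back to Hersch \cite{He}. Frank and Lieb \cite{FrLi} combined such a choice with a second variation for the conformally invariant Hardy--Littlewood--Sobolev inequality. Our problem has no conformal invariance.
\end{remarks*}

\section{Applications: Symmetry of Optimizers}

\subsection{Gagliardo--Nirenberg Inequalities}
For $2<p<p_*$ and $\vartheta=\frac{d(p-2)}{2sp}$, consider the sharp inequality
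\be\tag{GN}\label{GN}
\|f\|_{L^p}\leq\mathcal C_{d,s,p}\,\|(-\Delta)^{s/2}f\|_{L^2}^{\vartheta}\,\|f\|_{L^2}^{1-\vartheta}.
\ee
Its optimizers are known to be radial if $s\leq1$ (see \cite{FLS} and the references there), or if $p$ is even \cite{LeSo}.

\begin{theorem}\label{thm:GN}
Let $d\in\N$, $s>1$ and $2<p<p_*$. Every optimizer for \eqref{GN} is radial and real-valued, up to a translation and a constant phase, in each of the following cases.
\begin{itemize}
\item[(i)] $d\geq2s+1$.
\item[(ii)] $p>p_0$, where $p_0<p_*$ depends only on $d$ and $s$.
\end{itemize}
\end{theorem}

\begin{proof}
Take $L=(-\Delta)^s$ and $\lambda=1$. Minimizing the quotient in \eqref{def:S} over the dilates $f(b\,\cdot)$ gives a constant multiple of $\|(-\Delta)^{s/2}f\|_{L^2}^{2\vartheta}\|f\|_{L^2}^{2-2\vartheta}/\|f\|_{L^p}^2$. So every optimizer has the form $aQ(b\,\cdot)$ with a ground state $Q$. The same computation shows that ground states satisfy
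\be\label{eq:Poh}
\|Q\|_{L^2}^2=(1-\vartheta)\,\qq(Q).
\ee
In case (i) we have $d\geq4$, and Theorem \ref{thm:main} applies. Case (ii) follows from Lemma \ref{lem:real} and Propositions \ref{prop:crit} and \ref{prop:conc} below.
\end{proof}

\subsection{Ground States of the Biharmonic NLS}

\begin{theorem}\label{thm:bi}
Let $\beta\geq0$, $\lambda>0$ and $2<p<p_*$ with $s=2$. Let $Q$ be a ground state of
$$
\Delta^2Q-\beta\Delta Q+\lambda Q-|Q|^{p-2}Q=0\quad\mbox{in }\R^d.
$$
\begin{itemize}
\item[(i)] If $d\geq5$, then $Q$ is radial and real-valued, up to a translation and a constant phase.
\item[(ii)] If $d\geq1$, $\beta=0$ and $p$ is not an even integer, then $\|Q^\sharp\|_{L^p}<\|Q\|_{L^p}$.
\end{itemize}
\end{theorem}

Part (i) is a special case of Theorem \ref{thm:main}. It confirms the expectation of \cite{LeWe} in all dimensions $d\geq5$. Part (ii) is proved in Section \ref{sec:conc}. It shows that the second inequality in \eqref{ineq:LS} fails at the ground state itself. Thus the identity $Q=e^{i\alpha}Q^\sharp(\cdot-x_0)$, proved in \cite{LeSo} for even $p$, holds for no other exponent when $L=\Delta^2$.

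\section{Some Remarks and Open Problems}

One would like to know that optimizers for \eqref{GN} are radial for all $d$, $s$ and $p$. We do not prove this. The case left open is
$$
s>\max\{1,\tfrac{d-1}{2}\},\qquad 2<p\leq p_0(d,s),\qquad p\notin2\N,
$$
and we do not compute $p_0$. For the biharmonic operator, this leaves a bounded range of exponents in dimensions $d\leq4$. We also do not know whether Theorem \ref{thm:main} extends to ground states of all operators satisfying Assumption \ref{ass:1}.

The order $d-1$ is the natural limit of our method. If the exponent $(d-1)/2$ in Section \ref{sec:ang} is replaced by $s<d/2$, Stirling's formula shows that the quantity $D_\ell(0)/P_\ell(0)$ defined there equals $s(d-1-2s)\ell^{-2}+O(\ell^{-3})$. So the key inequality fails for high spherical harmonics once $2s>d-1$.

\section{Preliminary Facts about Ground States}

In this section $\omega\geq0$ is radial, $1+\omega$ is comparable to $(1+|\xi|^2)^s$, and $2<p<p_*$. We write $N(t)=|t|^{p-2}t$. A ground state satisfies $\qq(Q)=\|Q\|_{L^p}^p$ and $S_p=\|Q\|_{L^p}^{p-2}$.

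For a real solution $Q\neq0$, the bilinear form of $\hh$ satisfies $\hh(Q,\psi)=-(p-2)\int N(Q)\psi$, and in particular $\hh(Q)<0$. Therefore $Q$ has Morse index one if and only if
\be\label{eq:index}
\hh(\psi)\geq0\quad\mbox{for all real $\psi\in H^s(\R^d)$ with }\int_{\R^d}N(Q)\psi\,dx=0.
\ee
The next lemma is known. The real-valuedness is credited to Frank in \cite{LeSo}; see also \cite{LeWe}.

\begin{lemma}\label{lem:real}
Up to a constant phase, every ground state is real and has Morse index one.
\end{lemma}

\begin{proof}
Write $e^{i\alpha}Q=v+iw$ with $v,w$ real. Then
$$
S_p\|v^2+w^2\|_{L^{p/2}}=\qq(v)+\qq(w)\geq S_p\big(\|v^2\|_{L^{p/2}}+\|w^2\|_{L^{p/2}}\big).
$$
By the equality case of Minkowski's inequality, $\mathrm{Re}(e^{2i\alpha}Q^2)=v^2-w^2$ is a constant multiple of $|Q|^2$. Taking $\alpha=0$ and $\alpha=\pi/4$ shows that $Q^2$ is a constant multiple of $|Q|^2$. So $Q$ is real up to a constant phase. Expanding $\qq(Q+t\psi)\geq S_p\|Q+t\psi\|_{L^p}^2$ to second order in $t$ gives \eqref{eq:index}.
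\end{proof}

For $d\geq2$ we put $\theta=x/|x|$ and
$$
J_{jk}=x_j\partial_k-x_k\partial_j,\qquad T_k=\sum_{j=1}^d\theta_jJ_{jk}=|x|\partial_k-\theta_k\,x\cdot\nabla .
$$
We write $Jw=(J_{jk}w)_{j<k}$ and $Tw=(T_kw)_{1\leq k\leq d}$. Thus $Tw$ is the gradient of $\theta\mapsto w(r\theta)$ on $\Sph$. For real $v,w\in L^2$ with $Jv,Jw\in L^2$, Lagrange's identity gives
\be\label{eq:iso}
Tv\cdot Tw=Jv\cdot Jw\quad\mbox{almost everywhere}.
\ee
The operators $J_{jk}$ commute with radial multipliers, and $Jw=0$ if and only if $w$ is radial.

\begin{lemma}\label{lem:kernel}
Let $d\geq2$ and let $Q\in H^s(\R^d)$ be a real solution of \eqref{eq:NLS}. Then $J_{jk}Q\in H^s(\R^d)$, $\hh(J_{jk}Q)=0$, and
\be\label{eq:orth}
\int_{\R^d}N(Q)\,T_kQ\,dx=\frac{d-1}{p}\int_{\R^d}\theta_k|Q|^p\,dx .
\ee
\end{lemma}

\begin{proof}
Let $R_t$ be the rotations generated by $J_{jk}$, where $j\neq k$, and put $w_t=Q\circ R_t-Q$. Then $w_t/t\to J_{jk}Q$ in distributions as $t\to0$. Moreover,
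$$
(L+\lambda)w_t=V_tw_t,\qquad V_t=\int_0^1N'(Q+\tau w_t)\,d\tau\to N'(Q)\quad\mbox{in }L^{p/(p-2)}.
$$
Suppose that $\|w_t\|_{H^s}/|t|\to\infty$ along a sequence $t\to0$. Then $z_t=w_t/\qq(w_t)^{1/2}$ tends to zero in distributions, and hence weakly in $H^s$. By Rellich's theorem, $1=\qq(z_t)=\int V_tz_t^2\to0$, which is absurd. So $w_t/t$ converges weakly in $H^s$ to $J_{jk}Q$. In the limit we get $(L+\lambda)J_{jk}Q=N'(Q)J_{jk}Q$, and thus $\hh(J_{jk}Q)=0$.

Next we differentiate $\int\theta_j|Q\circ R_t|^p=\int(\theta_j\circ R_{-t})|Q|^p$ at $t=0$. Since $J_{jk}\theta_j=-\theta_k$, this gives $p\int\theta_jN(Q)J_{jk}Q=\int\theta_k|Q|^p$. Summing over $j\neq k$ yields \eqref{eq:orth}.
\end{proof}

\section{Equality, Failure, and the Proof of Theorem \ref{thm:rearr}}

\subsection{Proof of Part (i)}
The `if' part is clear. Suppose that $f\neq0$ and that equality holds in both inequalities. By \cite[Lemma 4.1]{LeSo}, equality in the first one means that $|\wf|=(\wf)^*$ almost everywhere. Put $a=(\wf)^*$. The set $\Omega=\{a>0\}$ is an open ball or all of $\R^d$, and $\wf=za$ with a measurable function $z$ of modulus one on $\Omega$. We have to show that $z(\xi)=e^{i(\alpha-2\pi x_0\cdot\xi)}$.

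If $p=\infty$, then $f$ is continuous and vanishes at infinity. So for some $x_0$ we have
$$
\Big|\int_\Omega e^{2\pi ix_0\cdot\xi}z(\xi)a(\xi)\,d\xi\Big|=\|f\|_{L^\infty}=\|f^\sharp\|_{L^\infty}=\int_\Omega a(\xi)\,d\xi,
$$
and the claim follows.

Now let $p=2n$ with $n\geq2$. The $n$-fold convolutions lie in $L^2$ by Young's inequality, and they satisfy $|\wf^{\,*n}|\leq a^{*n}$. By Plancherel's theorem their squared $L^2$-norms are $\|f\|_{L^p}^p$ and $\|f^\sharp\|_{L^p}^p$. Hence $|\wf^{\,*n}|=a^{*n}$ almost everywhere. Equality in the triangle inequality shows that $z(\xi_1)\cdots z(\xi_n)$ agrees almost everywhere on $\Omega^n$ with a measurable function of $\xi_1+\dots+\xi_n$. Fixing generic $\xi_3,\dots,\xi_n$, we obtain
$$
z(\xi)z(\eta)=Z(\xi+\eta)\quad\mbox{for a.\,e.~}(\xi,\eta)\in\Omega\times\Omega
$$
with a bounded measurable $Z$. Applying $\partial_{\xi_j}-\partial_{\eta_j}$ gives $\partial_jz\otimes z=z\otimes\partial_jz$ in the sense of distributions. We test in $\eta$ against some $\varphi\in C_c^\infty(\Omega)$ with $\int z\varphi=1$, and find $\partial_jz=c_jz$ with constants $c_j$. As $\Omega$ is connected, $z=Ce^{c\cdot\xi}$. Since $|z|=1$, we have $|C|=1$ and $c\in i\R^d$. \qed

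\subsection{Proof of Part (ii)}
We perturb the phase, as in the counterexamples to the majorant property on the circle \cite{HaLi,Bo}. Define $f_0$ by $\widehat{f_0}(\xi)=(1+\pi|\xi|^2)e^{-\pi|\xi|^2}$. This function is positive and decreasing in $|\xi|$, so $f_0=f_0^\sharp$. Explicitly,
$$
f_0(x)=\Big(1+\frac d2-\pi|x|^2\Big)e^{-\pi|x|^2}.
$$
The function $g=N(f_0)$ is radial, lies in $L^1\cap L^2$, and is smooth near the origin. It is not smooth everywhere: $f_0$ has a simple zero, and $N$ is smooth at $0$ only if $p$ is an even integer. By Lemma \ref{lem:pd}, the real, even, continuous function $\widehat g$ is negative on a nonempty open set $U=-U$.

Choose an odd real function $0\neq\phi\in C_c^\infty(U)$ with $|\phi|\leq1$, and put $\wf=e^{i\phi}\widehat{f_0}$. Then $f$ is a real Schwartz function with $|\wf|=(\wf)^*$ and $f^\sharp=f_0$. By convexity,
$$
\|f\|_{L^p}^p-\|f_0\|_{L^p}^p\geq p\int_{\R^d}g\,(f-f_0)\,dx=p\int_U\widehat g\,\widehat{f_0}\,(\cos\phi-1)\,d\xi>0 . \qed
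$$

\section{An Inequality for Angular Derivatives and the Proof of Theorem \ref{thm:main}}
\label{sec:ang}

Let $d\geq4$, $\sigma=(d-1)/2$ and $A=(-\Delta)^\sigma$. We use the Mellin diagonalization of $A$; see \cite{Ya}. If $Y$ is a spherical harmonic of degree $\ell$ and $h(r)Y(\theta)\in H^\sigma(\R^d)$, then
\be\label{eq:Mellin}
\|A^{1/2}(hY)\|_{L^2}^2=\|Y\|_{L^2(\Sph)}^2\int_\R P_\ell(\tau)\,|\MM h(\tau)|^2\,d\tau .
\ee
Here $\MM h(\tau)=(2\pi)^{-1/2}\int_0^\infty r^{d/2-\sigma-1-i\tau}h(r)\,dr$ and
$$
P_\ell(\tau)=4^\sigma\,\frac{\big|\Gamma\big(\frac12(\ell+\frac d2+\sigma+i\tau)\big)\big|^2}{\big|\Gamma\big(\frac12(\ell+\frac d2-\sigma+i\tau)\big)\big|^2}.
$$
Orthogonal harmonics give orthogonal contributions. For $\ell\geq1$ we set
$$
\Lambda_\ell=\ell(\ell+d-2),\qquad a_\ell=\frac{\ell}{2\ell+d-2},\qquad D_\ell=P_\ell-a_\ell P_{\ell+1}-(1-a_\ell)P_{\ell-1}.
$$

\begin{lemma}\label{lem:Gamma}
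We have $D_\ell(\tau)>0$ for all $\ell\geq1$ and $\tau\in\R$.
\end{lemma}

\begin{proof}
Fix $\tau$ and put $t=\tau^2+\frac14$. The functional equation of $\Gamma$ gives
$$
\frac{P_{\ell+1}}{P_{\ell-1}}=\frac{(\ell+d-2)(\ell+d-1)+t}{\ell(\ell-1)+t}=1+\frac{(d-1)(2\ell+d-2)}{\ell(\ell-1)+t}.
$$
Hence
$$
a_\ell P_{\ell+1}+(1-a_\ell)P_{\ell-1}=P_{\ell-1}\,\frac{\Lambda_\ell+t}{\ell(\ell-1)+t}.
$$
So we must show that
$$
z_\ell:=\frac{P_\ell}{P_{\ell-1}}\cdot\frac{\ell(\ell-1)+t}{\Lambda_\ell+t}>1 .
$$
Using the functional equation once more, we find
$$
z_\ell z_{\ell+1}=\frac{\big((\ell+d-2)(\ell+d-1)+t\big)\big(\ell(\ell+1)+t\big)}{(\Lambda_\ell+t)(\Lambda_{\ell+1}+t)}=1+\frac{(d-1)(d-3)\,t}{(\Lambda_\ell+t)(\Lambda_{\ell+1}+t)}.
$$
Since $d\geq4$, the right side is strictly decreasing in $\ell$. Therefore $z_\ell>z_{\ell+2}>z_{\ell+4}>\cdots$. By Stirling's formula this sequence tends to $1$, so $z_\ell>1$.
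\end{proof}

\begin{lemma}\label{lem:A}
Let $w\in L^2(\R^d)$ be real and not radial, with $Jw\in H^\sigma$. Then $Tw\in H^\sigma$ and
$$
\|A^{1/2}Tw\|_{L^2}<\|A^{1/2}Jw\|_{L^2}.
$$
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $Y$ be the restriction to $\Sph$ of a homogeneous harmonic polynomial $H$ of degree $\ell\geq1$. On the sphere, $T_kY=\partial_kH-\ell x_kH$. The polynomial $x_kH-(2\ell+d-2)^{-1}|x|^2\partial_kH$ is harmonic. Therefore
$$
TY=T^+Y+T^-Y,\qquad T^-Y=(1-a_\ell)\nabla H|_{\Sph},
$$
where the components of $T^\pm Y$ are harmonics of degree $\ell\pm1$. If $Y'$ has the same degree, then in $L^2(\Sph)$ we have $\langle TY,TY'\rangle=\Lambda_\ell\langle Y,Y'\rangle$ and $\langle\nabla H,\nabla H'\rangle=\ell(2\ell+d-2)\langle Y,Y'\rangle$. It follows that
$$
\langle T^-Y,T^-Y'\rangle=(1-a_\ell)\Lambda_\ell\langle Y,Y'\rangle,\qquad\langle T^+Y,T^+Y'\rangle=a_\ell\Lambda_\ell\langle Y,Y'\rangle .
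$$
If $Y'$ has degree $\ell+2$, then $\langle T^+Y,T^-Y'\rangle=\langle TY,TY'\rangle=0$. So, for a real orthonormal basis $(Y_{\ell i})$ of spherical harmonics, all the fields $T^\pm Y_{\ell i}$ are mutually orthogonal. Likewise, the fields $JY_{\ell i}$ have degree $\ell$, are mutually orthogonal, and have squared norm $\Lambda_\ell$.

\emph{Step 2.} Expand $w=\sum w_{\ell i}(r)Y_{\ell i}(\theta)$. The term with $\ell=0$ is annihilated by $J$ and $T$, so we discard it. If the sum is finite and $w_{\ell i}\in C_c^\infty(0,\infty)$, then Step 1 and \eqref{eq:Mellin} give
\be\label{eq:deficit}
\|A^{1/2}Jw\|_{L^2}^2-\|A^{1/2}Tw\|_{L^2}^2=\sum_{\ell\geq1}\sum_i\Lambda_\ell\int_\R D_\ell(\tau)\,|\MM w_{\ell i}(\tau)|^2\,d\tau .
\ee
We have $\|Jw\|_{H^\sigma}^2=\sum\Lambda_\ell\|w_{\ell i}Y_{\ell i}\|_{H^\sigma}^2$. Since $\sigma<d/2$, the space $C_c^\infty(\R^d\setminus\{0\})$ is dense in $H^\sigma$, so such finite sums are dense for this norm. By \eqref{eq:iso} and $0<D_\ell<P_\ell$, the map $T$ into $H^\sigma$ and the right side of \eqref{eq:deficit} are continuous for this norm. Thus \eqref{eq:deficit} holds in general. Its right side is positive because $w$ is not radial.
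\end{proof}

The passage from $A$ to $F(A)$ is a strict form of the operator Jensen inequality \cite{Da}.

\begin{proposition}\label{prop:L}
Let $L$ satisfy Assumption \ref{ass:2}. Let $w\in L^2(\R^d)$ be real and not radial, with $Jw\in H^s$. Then $Tw\in H^s$ and
$$
\langle Tw,L\,Tw\rangle<\langle Jw,L\,Jw\rangle .
$$
\end{proposition}

\begin{proof}
For $\mu>0$ put $v=(A+\mu)^{-1}w$. Then $v$ is not radial, and $Jv=(A+\mu)^{-1}Jw\in H^\sigma$. By completing the square, and then by \eqref{eq:iso} and Lemma \ref{lem:A},
\begin{align*}
\langle Tw,(A+\mu)^{-1}Tw\rangle&\geq2\langle Tw,Tv\rangle-\langle Tv,(A+\mu)Tv\rangle\\
&>2\langle Jw,Jv\rangle-\langle Jv,(A+\mu)Jv\rangle=\langle Jw,(A+\mu)^{-1}Jw\rangle .
\end{align*}
Since $\|Tw\|_{L^2}=\|Jw\|_{L^2}$, the asserted strict inequality holds for the operator $A(A+\mu)^{-1}=1-\mu(A+\mu)^{-1}$. We integrate it against $d\rho(\mu)$. If $b>0$ in \eqref{eq:CBF}, then $s=\sigma$, and Lemma \ref{lem:A} handles the term $bA$. The resulting inequality is strict because $F$ is not constant and $\langle Jw,L\,Jw\rangle$ is finite.
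\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $Q$ be a real solution with Morse index one. The function
$$
y\mapsto\int_{\R^d}\big(|x-y|-|x|\big)\,|Q(x)|^p\,dx
$$
is differentiable and tends to $+\infty$ as $|y|\to\infty$. After a translation, it attains its minimum at $y=0$. Then $\int\theta_k|Q|^p=0$ for every $k$, and \eqref{eq:orth} gives $\int N(Q)T_kQ=0$.

Suppose that $Q$ is not radial. By Lemma \ref{lem:kernel} and Proposition \ref{prop:L}, each $T_kQ$ lies in $H^s$, so it is admissible in \eqref{eq:index}. Since $|TQ|=|JQ|$ pointwise, we obtain
$$
0\leq\sum_k\hh(T_kQ)=\sum_k\hh(T_kQ)-\sum_{j<k}\hh(J_{jk}Q)=\langle TQ,L\,TQ\rangle-\langle JQ,L\,JQ\rangle<0 .
$$
This contradiction shows that $Q$ is radial. The statement about ground states follows from Lemma \ref{lem:real}. \qed

\section{Concentrated Ground States and the Proofs of Theorems \ref{thm:GN}(ii) and \ref{thm:bi}(ii)}
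\label{sec:conc}

In this section $d\geq1$, $L=(-\Delta)^s$ with $s>1$, and $\lambda=1$. We let $Q$ be a real ground state and put $g=N(Q)$. The kernel $G$ of $(L+1)^{-1}$ and the auxiliary functions $G_{d+2}$ and $\widetilde G$ are described in Lemma \ref{lem:G}.

We have $Q=G*g$. Since $p<p_*$, the usual iteration of Young's inequality shows that $Q$ is continuous and vanishes at infinity. By duality, $\langle h,G*h\rangle\leq S_p^{-1}\|h\|_{L^{p'}}^2$, with equality for $h=g$. Hence
\be\label{eq:dual}
\langle h,G*h\rangle\leq\langle g,G*g\rangle\quad\mbox{whenever}\quad\|h\|_{L^{p'}}=\|g\|_{L^{p'}} .
\ee
These double integrals converge absolutely, because $G\in L^{p/2}$.

\begin{lemma}\label{lem:tail}
There are $\eps_1,C>0$, depending only on $d$ and $s$, with the following property. If $|Q|^{p-2}\leq\eps\leq\eps_1$ outside a ball $B$, then
$$
\int_{B^c}(1+|x|)\,|g|\,dx\leq C\eps\int_B(1+|x|)\,|g|\,dx .
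$$
\end{lemma}

\begin{proof}
Put $Kh=1_{B^c}|Q|^{p-2}(G*h)$. Then $g1_{B^c}=K(g1_B)+K(g1_{B^c})$. On both $L^{p'}$ and $L^1((1+|x|)dx)$, the norm of $K$ is at most $\eps\int(1+|x|)|G|$. The claim follows by summing the Neumann series.
\end{proof}

\subsection{A Criterion for Symmetry}
We apply polarization \cite{BrSo} to the dual problem \eqref{eq:dual}; compare \cite{FGW} for fourth-order problems in a ball. The kernel $G$ need not be positive or decreasing. It has both properties near the origin, and this is enough when $Q$ is concentrated.

\begin{proposition}\label{prop:crit}
There are $R,\eps_0>0$, depending only on $d$ and $s$, such that $Q$ is radial about some point whenever $(p-1)|Q|^{p-2}\leq\eps_0$ outside a ball of radius $R$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:G} we can fix $R\leq1$ and $c_0,C_0>0$ such that $G$ and $G_{d+2}$ are at least $c_0$ on $(0,6R]$, and at least $-C_0$ on $(0,\infty)$. Suppose that $(p-1)|Q|^{p-2}\leq\eps$ outside $B_R(0)$, where $\eps$ is small. Constants below do not depend on $p$.

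\emph{Step 1: The center.} Put $m_\pm=\int_{B_R}g_\pm$ and $m=m_++m_-$. We may assume that $m_+\geq m_-$. By Lemma \ref{lem:tail}, $\int_{B_R^c}(1+|x|)|g|\leq C\eps m$. Taking $h=|g|$ in \eqref{eq:dual} gives
$$
0\geq\iint G(x-y)g_+(x)g_-(y)\,dx\,dy\geq c_0m_+m_--C\eps m^2 .
$$
So $m_-\leq C\eps m$, and $\int g\geq(1-C\eps)m$. For small $\eps$, the point $\int xg/\int g$ therefore lies in $B_{2R}$. We move it to the origin. Then
$$
\int_{\R^d}x\,g(x)\,dx=0,\qquad(p-1)|Q|^{p-2}\leq\eps\quad\mbox{outside }B_{3R}.
$$

\emph{Step 2: The reflected kernel.} Fix a unit vector $e$. Write $x_e=x\cdot e$, $\bar x=x-2x_ee$ and $H=\{x_e>0\}$. For $x,y\in H$, Lemma \ref{lem:G} gives
$$
k(x,y):=G(x-y)-G(x-\bar y)=\pi\int_{|x-y|^2}^{|x-y|^2+4x_ey_e}G_{d+2}(\sqrt t)\,dt .
$$
Thus $k\geq4\pi c_0x_ey_e$ if $x,y\in B_{3R}$, and $k\geq-4\pi C_0x_ey_e$ always. Moreover $|k(x,y)|\leq\widetilde G(x-y)-\widetilde G(x-\bar y)$, so that
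\be\label{eq:Schur}
\int_Hx_e|k(x,y)|\,dx\leq\int_{\R^d}x_e\,\widetilde G(x-y)\,dx=y_e\|\widetilde G\|_{L^1}.
\ee

\emph{Step 3: Polarization.} Put $h(x)=g(x)-g(\bar x)$ on $H$, and suppose that $h\neq0$. By Step 1, $\int_Hx_eh=0$. So the two integrals $\int_Hx_eh_\pm$ have a common value $\kappa>0$. For $x\in H\setminus B_{3R}$, the mean value theorem gives
$$
|h(x)|\leq\eps\,|Q(x)-Q(\bar x)|\leq\eps\int_H|k(x,y)|\,|h(y)|\,dy .
$$
By \eqref{eq:Schur}, we get $\int_{H\setminus B_{3R}}x_e|h|\leq\delta\kappa$ with $\delta=2\eps\|\widetilde G\|_{L^1}$. For small $\eps$ it follows that
$$
I:=\iint_{H\times H}k(x,y)h_+(x)h_-(y)\,dx\,dy\geq4\pi\kappa^2\big(c_0(1-\delta)^2-2C_0\delta\big)>0 .
$$
Now exchange the values $g(x)$ and $g(\bar x)$ at every $x\in H$ where $h(x)<0$. This preserves the $L^{p'}$-norm and the even part of $g$, and it replaces $h$ by $|h|$. The odd part of $g$ contributes $\frac12\iint_{H\times H}k(x,y)h(x)h(y)$ to $\langle g,G*g\rangle$. So the exchange increases $\langle g,G*g\rangle$ by $2I>0$, contradicting \eqref{eq:dual}.

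Hence $g$ is invariant under every reflection fixing the origin. Therefore $g$ and $Q$ are radial.
\end{proof}

\subsection{Concentration near the Critical Exponent}

\begin{proposition}\label{prop:conc}
Let $Q$ run through real ground states along a sequence $p\uparrow p_*$. After translations, $(p-1)\sup_{|x|\geq r}|Q(x)|^{p-2}\to0$ for every $r>0$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $\nu$ be the probability measure $|Q|^pdx/\|Q\|_{L^p}^p$. Fix $\eta\in\R^d$, and put $\chi=e^{2\pi i\eta\cdot x}$ and $c=\int\chi\,d\nu$. We apply \eqref{eq:index} to the real and imaginary parts of $(\chi-c)Q$. Since $\qq((\chi-c)Q)=\qq(\chi Q)-|c|^2\qq(Q)$ by the equation, we obtain
$$
(p-2)(1-|c|^2)\,\qq(Q)\leq\qq(\chi Q)-\qq(Q)\leq C_\eta\int_{\R^d}(1+\omega)^{1-\frac1{2s}}|\widehat Q|^2\,d\xi .
$$
By H\"older's inequality and \eqref{eq:Poh}, this gives $1-|c|^2\leq C_\eta(1-\vartheta)^{1/(2s)}/(p-2)$. The right side tends to zero, because either $p\to\infty$ or $\vartheta\to1$. By L\'evy's continuity theorem, the difference of two independent samples from $\nu$ tends to zero in probability. After translations, there are therefore radii $r_p\to0$ with $\nu(B_{r_p})\to1$.

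Write $g=g_1+g_2$ with $g_1=g1_{B_{r_p}}$. Then
$$
\|g\|_{L^{p'}}=S_p^{\frac{p-1}{p-2}},\qquad\|g_1\|_{L^1}\leq|B_{r_p}|^{1/p}\|g\|_{L^{p'}},\qquad\|g_2\|_{L^{p'}}=o(1)\|g\|_{L^{p'}} .
$$
It suffices to show that $\limsup\sup_{|x|\geq r}|Q|<1$ if $p_*=\infty$, and that this supremum tends to zero if $p_*<\infty$.

\emph{Step 2: The case $2s\geq d$.} For $|x|\geq r$ and large $p$,
\be\label{eq:split}
|Q(x)|\leq\|g_1\|_{L^1}\sup_{|y|\geq r/2}|G(y)|+\|G\|_{L^p}\|g_2\|_{L^{p'}} .
\ee
If $2s>d$, then $\qq(G)=G(0)$ and $\|G\|_{L^p}\to G(0)$. Testing \eqref{def:S} with $G$ gives $\limsup S_p\leq1/G(0)$. So the upper limit of \eqref{eq:split} is at most $\sup_{|y|\geq r/2}|G(y)|/G(0)$. This is less than $1$, because $\widehat G>0$ and $G$ vanishes at infinity.

If $2s=d$, then $\|G\|_{L^p}\leq\|\widehat G\|_{L^{p'}}\leq Cp$. Define $f$ by $\wf=\widehat G\,1_{\{|\xi|<e^p\}}$. Then $\qq(f)=f(0)\geq p/C$, and $f\geq f(0)/2$ on $\{|x|\leq e^{-p}/6\}$. Hence $S_p\leq C/p$, and \eqref{eq:split} tends to zero.

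\emph{Step 3: The case $2s<d$.} Now $S_p$ is bounded, so $\|g_1\|_{L^1}$ and $\|g_2\|_{L^{p'}}$ tend to zero. Also $|G(y)|\leq C|y|^{2s-d}$. Put $\gamma=2s/(p-2)$. For $t\geq r$ define
$$
\delta_t(x)=\min\{(|x|-t)_+,1\},\qquad M(t)=\sup_{x}\,\delta_t(x)^\gamma|Q(x)| .
$$
Let $\delta=\delta_t(x)>0$. We split $(G*g_2)(x)$ according to whether $|x-y|\geq\delta/2$ or not. In the second region $\delta_t(y)\geq\delta/2$. For $p$ near $p_*$ we get
$$
|Q(x)|\leq C_r\|g_1\|_{L^1}+C\delta^{-(d-2s-d/p)}\|g_2\|_{L^{p'}}+C\delta^{2s}\big((2/\delta)^\gamma M(t)\big)^{p-1}.
$$
Since $d-2s-d/p\leq(d-2s)/2\leq\gamma$ and $2s-\gamma(p-1)=-\gamma$, it follows that
$$
M(t)\leq o(1)+CM(t)^{p-1}\quad\mbox{uniformly in }t\geq r .
$$
For each $p$, the function $M$ is continuous and tends to zero as $t\to\infty$. Since $p-1\to p_*-1>1$, this forces $M(r)=o(1)$. Hence $\sup_{|x|\geq2r}|Q|\to0$, and $r$ was arbitrary.
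\end{proof}

Together, the two propositions prove Theorem \ref{thm:GN}(ii).

\subsection{Proof of Theorem \ref{thm:bi}(ii)}
By scaling we may take $\lambda=1$. Suppose that $\|Q^\sharp\|_{L^p}\geq\|Q\|_{L^p}$. Since $\qq(Q^\sharp)\leq\qq(Q)$, the radial function $u=Q^\sharp$ is also a ground state. It is continuous and $\widehat u\geq0$, so $u(0)>0$. By elliptic regularity, $u$ is smooth near the origin. By Lemma \ref{lem:pd}, it is smooth on $\R^d$, and so is $N(u)=\Delta^2u+u$. We show that $u$ has a simple zero. This is a contradiction, since $N$ is not smooth at $0$.

\emph{Step 1: $u$ has a zero.} Suppose that $u>0$. By Lemma \ref{lem:tail}, both $N(u)$ and $u=G*N(u)$ are integrable. Choose a smooth function $\phi$ with $\phi(t)=\|u\|_{L^\infty}^{(p-2)/4}\,t$ for $t\leq1$, and with $\phi$ constant for $t\geq2$. Put $\zeta(x)=\exp(X\phi(x_1/X))$. This function is bounded together with its derivatives, and
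$$
\Delta^2\zeta/\zeta=\phi'(x_1/X)^4+O(1/X).
$$
For large $X$ we get $\Delta^2\zeta+\zeta-u^{p-2}\zeta>0$ everywhere, because $u$ is small on $\{x_1\geq X\}$. But by the equation, the integral of this function against $u$ vanishes. So $u(r_0)=0$ for some radius $r_0>0$.

\emph{Step 2: The zero is simple.} Suppose that $u'(r_0)=0$. Then $u_1=u1_{B_{r_0}}$ and $u_2=u-u_1$ lie in $H^2(\R^d)$. Neither vanishes identically, by $u(0)>0$ and uniqueness for the radial ODE. Since their supports do not overlap, $\hh(u_1,u_2)=0$ and $\hh(u_i)=-(p-2)\|u_i\|_{L^p}^p<0$. This contradicts Lemma \ref{lem:real}. \qed

\appendix

\section{Two Auxiliary Results}

Both lemmas are classical.

\begin{lemma}\label{lem:pd}
Let $f\in L^2(\R^d)$ with $\wf\geq0$. If $f$ is smooth near the origin, then $f$ is smooth on $\R^d$.
\end{lemma}

\begin{proof}
Let $\gamma_\eps$ be the Gaussian with Fourier transform $e^{-\pi\eps|\xi|^2}$. For every $k\geq0$,
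$$
\int_{\R^d}|2\pi\xi|^{2k}e^{-\pi\eps|\xi|^2}\wf(\xi)\,d\xi=(-\Delta)^k(\gamma_\eps*f)(0)
$$
stays bounded as $\eps\to0$. By monotone convergence, all moments of $\wf$ are finite.
\end{proof}

\begin{lemma}\label{lem:G}
Let $s>1$. Let $G_n(|x|)$ be the inverse Fourier transform of $(1+|2\pi\xi|^{2s})^{-1}$ in $\R^n$, and write $G=G_d$.
\begin{itemize}
\item[(i)] $G_n$ is smooth on $(0,\infty)$, and $G_n(r)=O(r^{-n-2s})$ as $r\to\infty$.
\item[(ii)] As $r\to0$, $G_n(r)$ is asymptotic to a positive multiple of $r^{2s-n}$, $\log(1/r)$ or $1$, according as $2s<n$, $2s=n$ or $2s>n$.
\item[(iii)] $G'(r)=-2\pi r\,G_{d+2}(r)$.
\item[(iv)] The function $\widetilde G(x)=\int_{|x|}^\infty|G'(r)|\,dr$ satisfies $|G|\leq\widetilde G$ and $\int_{\R^d}(1+|x|)\widetilde G\,dx<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Denote the multiplier by $m$. We have $|\partial^\alpha(m-1)|\leq C_\alpha|\xi|^{2s-|\alpha|}$ for $|\xi|\leq1$, and $|\partial^\alpha m|\leq C_\alpha|\xi|^{-2s-|\alpha|}$ for $|\xi|\geq1$. A dyadic decomposition and integration by parts give (i).

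If $2s>n$, then $m$ is positive and integrable, and (ii) is clear. Otherwise, $m-(1+|2\pi\xi|^2)^{-s}$ is a symbol of order $-2s-2$ at infinity. So $G_n$ has the same leading singularity as the Bessel kernel of order $2s$; see \cite[Chapter V, \S3]{St}.

Part (iii) follows from the formula for radial Fourier transforms and the identity $(t^{-\nu}\mathcal J_\nu(t))'=-t^{-\nu}\mathcal J_{\nu+1}(t)$ for the Bessel functions $\mathcal J_\nu$. By (i)--(iii), $\int_0^\infty(r^d+r^{d+1})|G'(r)|\,dr<\infty$, which gives (iv).
\end{proof}

\end{document}
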